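# The Boundary of the Gelfand–Tsetlin Graph with Macdonald Multiplicities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Setting all variables equal to one in the branching rule for Macdonald polynomials produces Markov kernels between signatures of consecutive lengths. We find all limits of these kernels as the number of variables goes to infinity, for arbitrary fixed $q,t\in(-1,1)$. Normalized Macdonald polynomials converge if and only if the rows, columns and sizes of the positive and negative parts of the signature have limiting frequencies, and the limit is an explicit product. We classify the Gibbs measures on infinite Gelfand–Tsetlin patterns with Macdonald weights and prove a law of large numbers for them. For $q=t$ these are the theorems of Edrei, Voiculescu, and Vershik and Kerov. For nonnegative signatures we obtain a new proof of Kerov's conjecture, first established by Matveev.

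*Key words:* Macdonald polynomials; branching rule; Gelfand–Tsetlin graph; Gibbs measures; total positivity

## 1 Introduction

### 1.1 Overview

The branching rule for Schur polynomials, evaluated at $x_1=x_2=\dots=1$, defines the Gelfand–Tsetlin graph. Its boundary parametrizes the extreme characters of $U(\infty)$, the totally positive doubly infinite Toeplitz matrices, and the extreme Gibbs measures on infinite interlacing arrays. The boundary was found by Edrei [5] and Voiculescu [19], see also [2]. Vershik and Kerov [18] described its points as limits of normalized Schur polynomials.

Several deformations of this theory are known.

- (Jack polynomials) Okounkov and Olshanski [12] proved the Vershik–Kerov asymptotics and found the boundary for every value of the Jack parameter.
- (Principal specialization) When the variables form a geometric progression, the boundary was found by Gorin [6] for Schur polynomials. Macdonald and Hall–Littlewood versions are due to Cuenca [4], Olshanski [13] and Van Peski [17]. Petrov [15] took a limit of the same Macdonald kernels and obtained noncolliding walks with an absorbing wall.
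- (Young graph) Matveev [11] proved Kerov's conjecture on the specializations which are nonnegative on Macdonald functions. Gorin [7] recently proved the law of large numbers for the associated random partitions.

The approaches to the Gelfand–Tsetlin graph in [1, 4, 8, 12, 14] start from a product formula for the normalizing value of the polynomial. No such formula is available for $P_\lambda(1,\dots,1\mid q,t)$ when $q\ne t$. To our knowledge, the Macdonald deformation of the classical graph, with all variables equal to one, has remained open, including the Hall–Littlewood and $q$-Whittaker cases.

The goal of this paper is to solve this problem for all $q,t\in(-1,1)$. We replace exact formulas by estimates accurate up to $e^{o(N)}$, where $N$ is the number of variables. The Pieri rules give a coefficientwise upper bound on $P_\lambda$, and an explicit family of patterns gives a matching lower bound on $P_\lambda(1,\dots,1)$. Together they force the weight of a random pattern to look like an i.i.d. sequence.

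The splitting of a diagram into long rows, long columns and a thin remainder goes back to Vershik and Kerov. Our treatment of the remainder is related to the diffusivity argument of [11], and approximations of skew Macdonald polynomials are also used in [7]. The passage from one-sided to two-sided series adapts the Szegő-type limit of Toeplitz minors [3]. We do not use the results of [7, 11].

### 1.2 Main results

Fix $q,t\in(-1,1)$. Let $\mathbb{GT}_N$ be the set of signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$. The positive entries of $\lambda$ form a partition $\lambda^+$, and the absolute values of its negative entries form a partition $\lambda^-$. Put $|\lambda|=\sum\lambda_i$ and $\|\lambda\|=|\lambda^+|+|\lambda^-|$. The branching rule (2.1) gives the Markov kernels

$$\Lambda^N_{N-1}(\lambda,\mu)=\psi_{\lambda/\mu}\,\frac{P_\mu(1^{N-1})}{P_\lambda(1^N)}\,\mathbf 1_{\mu\prec\lambda},\qquad \Lambda^N_K=\Lambda^N_{N-1}\cdots\Lambda^{K+1}_K. \tag{1.1}$$

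A *Gibbs measure* is the law of a sequence $\lambda^{(1)}\prec\lambda^{(2)}\prec\cdots$, $\lambda^{(n)}\in\mathbb{GT}_n$, which, read downwards, is a Markov chain with these kernels. The *weights* of the sequence are $w_n=|\lambda^{(n)}|-|\lambda^{(n-1)}|$, where $|\lambda^{(0)}|=0$.

Let $\Omega$ be the set of tuples $\omega=(a^\pm,b^\pm,d^\pm)$, where $a^\pm$ and $b^\pm$ are nonincreasing nonnegative sequences and

$$\gamma^\pm:=d^\pm-\sum_i(a_i^\pm+b_i^\pm)\ge0,\qquad b_1^++b_1^-\le1 .$$

We call a sequence $\lambda=\lambda(N)\in\mathbb{GT}_N$ *regular with limit* $\omega$ if for all $i$

$$\frac{\lambda_i^\pm}{N}\to a_i^\pm,\qquad \frac{(\lambda^\pm)'_i}{N}\to b_i^\pm,\qquad \frac{|\lambda^\pm|}{N}\to d^\pm .$$

Set

$$G(u)=\frac{(tu;q)_\infty}{(u;q)_\infty}=\sum_{r\ge0}v_ru^r=\exp\sum_{k\ge1}\frac{\kappa_ku^k}{k},\qquad v_r=\frac{(t;q)_r}{(q;q)_r},\quad \kappa_k=\frac{1-t^k}{1-q^k}.$$

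The numbers $v_r$ are bounded away from $0$ and $\infty$. For $a\ge0$ define $\alpha(a)\in[0,1)$ by $\sum_k\kappa_k\alpha(a)^k=a$. Then $G(\alpha(a)z)/G(\alpha(a))$ is the generating function of a distribution with mean $a$. Put $\alpha_i^\pm=\alpha(a_i^\pm)$ and

$$\Phi_\omega(z)=\Phi^+_\omega(z)\Phi^-_\omega(z^{-1}),\qquad \Phi_\omega^\pm(z)=e^{\gamma^\pm(z-1)}\prod_{i\ge1}\frac{G(\alpha_i^\pm z)}{G(\alpha_i^\pm)}\,\bigl(1-b_i^\pm+b_i^\pm z\bigr). \tag{1.2}$$

We identify distributions on $\mathbb Z$ with their generating functions.

**Theorem 1.1.** *For a sequence $\lambda=\lambda(N)\in\mathbb{GT}_N$ the following are equivalent:*

1. *$P_\lambda(z,1^{N-1})/P_\lambda(1^N)$ converges on $|z|=1$ to a function continuous at $z=1$;*
2. *for every $K$, the measures $\Lambda^N_K(\lambda,\cdot)$ converge to a probability measure on $\mathbb{GT}_K$;*
3. *the sequence is regular.*

*If it is regular with limit $\omega$, then for every $K$, uniformly on $|z_1|=\dots=|z_K|=1$,*

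$$\lim_{N\to\infty}\frac{P_\lambda(z_1,\dots,z_K,1^{N-K})}{P_\lambda(1^N)}=\Phi_\omega(z_1)\cdots\Phi_\omega(z_K). \tag{1.3}$$

**Theorem 1.2.** *For each $\omega\in\Omega$ there is a unique Gibbs measure $M^\omega$ whose weights are i.i.d. with law $\Phi_\omega$. Every Gibbs measure equals $\int M^\omega\,\pi(d\omega)$ for a unique Borel probability measure $\pi$ on $\Omega$. Under $M^\omega$, the sequence $\lambda^{(N)}$ is almost surely regular with limit $\omega$.*

**Theorem 1.3.** *Let $\Phi$ be a probability distribution on $\mathbb Z$. The product $\Phi(z_1)\cdots\Phi(z_N)$ is a nonnegative linear combination of the $P_\lambda$, $\lambda\in\mathbb{GT}_N$, for every $N$ if and only if $\Phi=\Phi_\omega$ for some $\omega\in\Omega$. This $\omega$ is unique.*

### 1.3 Outline

Section 2 collects formulas and estimates for Macdonald polynomials. In Section 3 we prove (1.3). In Section 4 we classify the Gibbs measures and complete the proofs of all three theorems. Section 5 discusses two special cases.

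## 2 Review of Macdonald polynomials

We follow [10, Chapter VI]. The formulas quoted from there extend to $q,t\in(-1,1)$ by analytic continuation, with $0^0=1$. Put $\vartheta=\max(|q|,|t|,\frac12)$. The letter $C$ denotes positive constants depending on $q,t$, and in Section 3 also on $\omega$. We write $F\preceq F'$ if $F'-F$ has nonnegative monomial coefficients.

### 2.1 Branching

The rule $P_{\lambda+1^N}=x_1\cdots x_NP_\lambda$ extends Macdonald polynomials to signatures. Write $\mu\prec\lambda$ if $\lambda_1\ge\mu_1\ge\lambda_2\ge\cdots$. Then

$$P_\lambda(x_1,\dots,x_N)=\sum_{\mu\prec\lambda}\psi_{\lambda/\mu}\,P_\mu(x_1,\dots,x_{N-1})\,x_N^{|\lambda|-|\mu|}, \tag{2.1}$$

where, with $\mathsf f(u)=(tu;q)_\infty/(qu;q)_\infty$,

$$\psi_{\lambda/\mu}=\prod_{1\le i\le j\le N-1}\frac{\mathsf f(q^{\mu_i-\mu_j}t^{j-i})\,\mathsf f(q^{\lambda_i-\lambda_{j+1}}t^{j-i})}{\mathsf f(q^{\lambda_i-\mu_j}t^{j-i})\,\mathsf f(q^{\mu_i-\lambda_{j+1}}t^{j-i})}>0. \tag{2.2}$$

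Thus $P_\lambda\succeq x^\lambda$. Formula (2.2) is invariant under the reflection $\lambda\mapsto\lambda^*=(-\lambda_N,\dots,-\lambda_1)$, so $P_{\lambda^*}(x)=P_\lambda(x^{-1})$.

For partitions, $\psi_{\lambda/\mu}$ does not depend on padding by zeros, and [10, (VI.6.24)] gives a second expression:

$$\psi_{\lambda/\mu}=\prod_{i<j}\chi(\mu_i'-\mu_j',\,j-i),\qquad \chi(h,d)=\frac{(1-t^hq^{d-1})(1-t^{h-1}q^{d+1})}{(1-t^hq^d)(1-t^{h-1}q^d)}. \tag{2.3}$$

Here column $j$ meets the strip $\lambda/\mu$ and column $i$ does not.

Let $L_{ij}$ be the logarithm of the $(i,j)$ factor in (2.2). Since $|\log\mathsf f(u)|\le C|u|$ on $[-1,1]$, we have

$$|L_{ij}|\le C\vartheta^{\,j-i+\mu_i-\mu_j},\qquad L_{ij}=0\ \text{ if }\lambda_i=\mu_i\text{ or }\mu_j=\lambda_{j+1}. \tag{2.4}$$

Distances between boxes are measured in the $\ell^1$ metric.

**Lemma 2.1.** *Let $\mu\prec\lambda$.*

*(a) For partitions, $|\log\psi_{\lambda/\mu}|\le C|\lambda/\mu|$.*

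*(b) For $\lambda\in\mathbb{GT}_n$,*
$$\bigl|\log\psi_{\lambda/\mu}-\log(\psi_{\lambda^+/\mu^+}\psi_{\lambda^-/\mu^-})\bigr|\le C\vartheta^{\,n-\ell(\lambda^+)-\ell(\lambda^-)}.$$

*(c) Any change of $\lambda_1$ and $\mu_1$ which preserves interlacing changes $\log\psi_{\lambda/\mu}$ by at most $C$.*

*(d) For partitions, let $\tilde\psi$ be the product of the branching coefficients along any chain from $\mu$ to $\lambda$ which adds one box at a time. Suppose that at most $p$ boxes of $\lambda/\mu$ are within distance $D$ of another box of $\lambda/\mu$. Then $|\log(\psi_{\lambda/\mu}/\tilde\psi)|\le C(p+\vartheta^D|\lambda/\mu|)$.*

*Proof.* By (2.4), $\sum_j|L_{ij}|\le C$ for each $i$, and this sum vanishes if $\lambda_i=\mu_i$. This gives (a) and (c).

For (b), define $L^+_{ij}$ and $L^-_{ij}$ by replacing all entries with their maxima, respectively minima, with $0$. If $\lambda_{j+1}\ge0$ or $\lambda_i\le0$, then $L_{ij}=L^+_{ij}+L^-_{ij}$. The other pairs satisfy $i\le\ell(\lambda^+)$ and $j\ge n-\ell(\lambda^-)$, and we sum the bound $C\vartheta^{j-i}$ over them.

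For (d), formula (2.3) shows that $\tilde\psi/\psi_{\lambda/\mu}$ is a product of factors $\chi(h,j-i)$ with $h\ge\max(1,\mu_i'-\mu_j')$, one for each pair of boxes of the strip. The logarithm of such a factor is at most $C\vartheta^{\mathrm{dist}}$ in absolute value, where $\mathrm{dist}$ is the distance between the two boxes. A horizontal strip has at most two boxes at a given distance from a given box, and (d) follows. ∎

### 2.2 Pieri rules

Define $g_r$ by $\sum_r g_ru^r=\prod_iG(ux_i)$, and let $e_r$ be the elementary symmetric polynomials. By [10, (VI.6.24)], $g_rP_\mu$ and $e_rP_\mu$ are nonnegative combinations of the $P_\lambda$ with $\lambda_i\ge\mu_i$ for all $i$ and $|\lambda|=|\mu|+r$.

**Lemma 2.2.** *Let $\lambda\in\mathbb{GT}_N$ with $\lambda_1>0$. If $\mu\in\mathbb{GT}_N$ is obtained by deleting the first row of $\lambda^+$, then $P_\lambda\preceq Cg_{\lambda_1}P_\mu$. If it is obtained by deleting the first column of $\lambda^+$, then $P_\lambda\preceq e_{\ell(\lambda^+)}P_\mu$.*

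*Proof.* Add a large constant to all entries and apply [10, (VI.6.24)]. In the second case the coefficient of $P_\lambda$ is $1$. In the first case it is
$$\prod\frac{1-q^{\mathrm{arm}}t^{\mathrm{leg}+1}}{1-q^{\mathrm{arm}+1}t^{\mathrm{leg}}},$$
taken over the first row of $\lambda^+$. The arms in a row are distinct, so this product is at least $C^{-1}$. ∎

### 2.3 Cauchy identity and orthogonality

Write $Q_\lambda=B_\lambda P_\lambda$, where $B_\lambda>0$, for the dual basis. For specializations $\rho,\rho'$ put $\Pi(\rho;\rho')=\exp\sum_k\kappa_kp_k(\rho)p_k(\rho')/k$. The skew Cauchy identity reads

$$\Pi(\rho;\rho')P_\mu(\rho')=\sum_\lambda Q_{\lambda/\mu}(\rho)P_\lambda(\rho'). \tag{2.5}$$

The $P_\lambda$, $\lambda\in\mathbb{GT}_N$, are orthogonal for the scalar product $\langle\cdot,\cdot\rangle_N$ on the unit torus with weight $\prod_{i\ne j}(z_i/z_j;q)_\infty/(tz_i/z_j;q)_\infty$. Normalize it by $\langle1,1\rangle_N=1$. For partitions with $\ell(\lambda)\le N$ we have [10, Section VI.9, Example 1]

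$$B_\lambda\langle P_\lambda,P_\lambda\rangle_N=\prod_{(i,j)\in\lambda}\frac{1-q^{j-1}t^{N-i+1}}{1-q^{j}t^{N-i}}. \tag{2.6}$$

The right-hand side is bounded uniformly in $\lambda$ and $N$, and it tends to $1$ for fixed $\lambda$.

### 2.4 Random patterns

Let $\mathbb P_\lambda$ be the law of the pattern $\lambda^{(1)}\prec\dots\prec\lambda^{(N)}=\lambda$ generated by the kernels (1.1). The probability of a pattern is proportional to the product of its branching coefficients, and

$$\mathbb E_\lambda\bigl[z_1^{w_1}\cdots z_N^{w_N}\bigr]=P_\lambda(z_1,\dots,z_N)/P_\lambda(1^N). \tag{2.7}$$

In particular, the weights are exchangeable. By orthogonality, under any mixture of the $\mathbb P_\lambda$ the law of $(w_1,\dots,w_n)$ determines the law of $\lambda^{(n)}$.

**Lemma 2.3.** *If $w_1$ is tight in a family of mixtures of the $\mathbb P_\lambda$, then so is $\lambda^{(n)}$ for each fixed $n$.*

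*Proof.* Use induction on $n$. By interlacing and reflection it suffices to bound $\lambda_1^{(n)}$ from above. Given all other entries, $\lambda_1^{(n-1)}$ ranges over an interval with right endpoint $\lambda^{(n)}_1$. By Lemma 2.1(c), its law is uniform up to a bounded factor. Hence for $L'>L$

$$\mathbb P\bigl(|\lambda_1^{(n-1)}|\le L,\ \lambda_1^{(n)}\ge L'\bigr)\le C(2L+1)/(L'-L).\qquad∎$$

## 3 Limit transition

In this section $\lambda=\lambda(N)$ is regular with limit $\omega$. We prove the following statement.

**Proposition 3.1.** *Under $\mathbb P_\lambda$, the empirical distribution $N^{-1}\sum_i\delta_{w_i}$ converges to $\Phi_\omega$ in probability.*

By exchangeability, this implies that the law of $(w_1,\dots,w_K)$ converges in total variation to $\Phi_\omega^{\otimes K}$. In view of (2.7), that is (1.3).

### 3.1 Setup

Put $\hat b_j=b_j^+$ for $j\ge1$ and $\hat b_j=1-b^-_{1-j}$ for $j\le0$. This doubly infinite sequence is nonincreasing, with limits $1$ and $0$. Replacing $\hat b_j$ by $\hat b_{j+1}$, while keeping $a^\pm$ and $\gamma^\pm$, is a bijection of $\Omega$ which divides $\Phi_\omega$ by $z$. We call it the *shift*.

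The shift is the effect on $\omega$ of replacing $\lambda$ by $\lambda-1^N$, which lowers every weight by one. We may therefore assume $\hat b_0>\hat b_1$, that is,

$$b_1^++b_1^-<1. \tag{3.1}$$

We will use the concave functions

$$I(a)=\inf_{0<\alpha<1}\bigl(\log G(\alpha)-a\log\alpha\bigr),\qquad J(b)=\inf_{\beta>0}\bigl(\log(1+\beta)-b\log\beta\bigr).$$

For $a>0$ and $0<b<1$, the infima are attained at $\alpha(a)$ and $b/(1-b)$. Both functions vanish at $0$. On $[0,\frac12]$ they are at most $Ch$, where $h(a)=a\log(e/a)$.

### 3.2 Thin diagrams

Let $f^\nu$ be the number of standard tableaux of shape $\nu$. Fix $D\ge1$. A label $s$ of a standard tableau is *crowded* if there is a label $s'\neq s$ with $|s-s'|\le D$ whose box is within distance $D$ of the box of $s$.

**Lemma 3.2.** *For all $A,B,D\ge1$ and $y>0$ there is $\varepsilon_0>0$ such that the following holds for large $N$. If $|\nu|\le AN$ and $\nu_1,\nu_1'\le\varepsilon_0N$, then at most $e^{-BN}f^\nu$ standard tableaux of shape $\nu$ have more than $yN$ crowded labels.*

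*Proof.* Let $m=|\nu|$, and let $(u_1,\dots,u_r\mid u_1',\dots,u_r')$ be the Frobenius coordinates of $\nu$. Cut $\nu$ into $r$ row pieces, lying on or to the right of the diagonal, and $r$ column pieces, lying below it. A standard tableau is determined by the word whose $s$-th letter is the piece containing $s$.

The number of words with the required letter counts is at most $m!/\prod u_i!\,u_i'!$. Frobenius' formula states that

$$f^\nu=\frac{m!}{\prod_i u_i!\,u_i'!}\cdot\frac{\prod_{i<j}(u_i-u_j)(u_i'-u_j')}{\prod_{i,j}(u_i+u_j'+1)} .$$

The numerator of the last fraction is at least $\prod_{j<r}j!^2\ge(r/C)^{r^2-r}$. Its denominator is at most $(m/r)^{r^2}$, by the inequality of arithmetic and geometric means. Since $r^2\le m$, there are at most $C^mf^\nu$ words.

Call position $s$ of a word a *repeat* if one of the preceding $D$ letters is a piece of the same kind with index within $D$ of that of the $s$-th letter. If two labels make each other crowded, then the larger one is a repeat, or its box has content at most $D$ in absolute value. There are at most $(2D+1)\sqrt m$ such boxes. Thus, for large $N$, more than $yN$ crowded labels force at least $2\sigma N$ repeats, where $\sigma=y/(3D+3)$.

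At least $\sigma N$ of these repeats occur at positions with more than $\sigma N$ letters left to be drawn. In a uniformly random word, such a position is a repeat with conditional probability at most $D(2D+1)\varepsilon_0/\sigma$, given the earlier letters. So the number of tableaux in question is at most

$$(2C)^{AN}\bigl(D(2D+1)\varepsilon_0/\sigma\bigr)^{\sigma N}f^\nu .$$

It remains to take $\varepsilon_0$ small. ∎

**Proposition 3.3.** *For all $A\ge1$ and $\delta>0$ there are $\varepsilon_0>0$ and $y\in(0,\delta]$ such that the following holds for large $N$. If $m=|\nu|\le AN$ and $\nu_1,\nu_1'\le\varepsilon_0N$, then for some number $Z>0$*

$$P_\nu(1^n)\ge e^{-\delta N}Z\qquad\text{for }(1-\varepsilon_0)N\le n\le N, \tag{3.2}$$

$$P_\nu(x_1,\dots,x_N)\preceq e^{\delta N}Z\Bigl(\prod_{i=1}^N\Theta(x_i)+R(x)\Bigr),\qquad \Theta(z)=e^{\frac mN(z-1)}\frac{1-y}{1-yz}. \tag{3.3}$$

*Here $R\succeq0$ and $R(1^N)\le e^{-N}$.*

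*Proof.* Assume $m\ge1$. For a standard or semistandard tableau $T$ of shape $\nu$, let $\psi_T$ be the product of its branching coefficients. By Lemma 2.1(a), $C^{-m}\le\psi_T\le C^m$. Put

$$Y=\sum_{T\text{ standard}}\psi_T,\qquad Z=YN^m/m!.$$

We choose $B$ large depending on $A$, then $D$ large and $y$ small, and finally $\varepsilon_0$ small enough for Lemma 3.2. Below, $\zeta$ denotes positive quantities which these choices make arbitrarily small. Call a standard tableau *good* if it has at most $yN$ crowded labels. By Lemma 3.2, the good tableaux contribute at least $Y/2$ to $Y$.

A standard tableau $T$ *refines* a semistandard tableau $U$ if it lists the boxes with entry $1$ first, then those with entry $2$, and so on. The tableau $U$ is determined by $T$ and the weight of $U$.

*Lower bound.* Let $n'=n-\lceil yN+AN/D\rceil$. Take a good $T$ and $w\in\mathbb Z_{\ge0}^{n'}$ with $\sum w_i=m$. Split the labels of $T$ into consecutive blocks of sizes $w_i$. Cut the blocks further before each crowded label and before each multiple of $D$, and append empty blocks to obtain a vector $\tilde w$ with $n$ parts.

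A new block has at most $D$ labels, of which at most one is crowded. Its boxes are therefore more than $D$ apart, so it is a horizontal strip. Thus $(T,\tilde w)$ defines a semistandard tableau $U$ with exactly $\prod\tilde w_i!$ refinements. By Lemma 2.1(d), $\psi_U\ge e^{-\zeta N}\psi_T$.

We have $\prod\tilde w_i!\le\prod w_i!$. The vector $w$ is recovered from $\tilde w$ by marking at most $n-n'$ cuts, which can be done in at most $e^{\zeta N}$ ways. Therefore

$$P_\nu(1^n)\ge e^{-\zeta N}\sum_{T\text{ good}}\sum_w\frac{\psi_T}{\prod w_i!}\ge e^{-\zeta N}\,\frac Y2\,\frac{n'^m}{m!}\ge e^{-\delta N}Z .$$

*Upper bound.* Call a box of a semistandard tableau $U$ *close* if another box with the same entry is within distance $D$. Close boxes are crowded in the refinement which reads each strip from left to right. There are at most $2^{N+m}$ possible weights. Hence the tableaux $U$ with more than $yN$ close boxes have total $\psi$-mass at most $2^{N+m}C^me^{-BN}f^\nu$. This is at most $e^{-N}Z$ for large $B$, because $Z\ge C^{-m}A^{-m}f^\nu$. We put these tableaux into $R$.

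For any other $U$, write its weight as $w'+w''$, where $w''$ counts the close boxes. Boxes sharing both a row and an entry are close, so $U$ has at least

$$\prod_i(w_i'+w_i'')!/w_i''!\ge\prod_i w_i'!$$

refinements $T$. Each of them satisfies $\psi_U\le e^{\zeta N}\psi_T$ by Lemma 2.1(d). So the tableaux with given $w',w''$ have total mass at most $e^{\zeta N}Y/\prod w_i'!$. Their combined contribution to $P_\nu$ is thus dominated by

$$e^{\zeta N}Y\sum_{r\le\min(m,yN)}h_r\,\frac{p_1^{m-r}}{(m-r)!}\ \preceq\ e^{\zeta N}Y\sum_{r\le \min(m,yN)}\frac{(m/N)^{r-m}e^m}{y^{r}(1-y)^{N}}\prod_i\Theta(x_i),$$

where $h_r$ is the complete homogeneous polynomial. By Stirling's formula, $(eN/m)^m\le e^{o(N)}N^m/m!$. Also $(A/y)^{yN}(1-y)^{-N}\le e^{\zeta N}$. This proves (3.3). ∎

### 3.3 Long rows and columns

Fix $\delta>0$, and take $\varepsilon_0$ from Proposition 3.3 with $A=d^++d^-+1$. Fix

$$0<\varepsilon\le\min\bigl(\delta,\ \varepsilon_0/6,\ (1-b_1^+-b_1^-)/12\bigr).$$

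The following choices are made for each sign, which we omit from the notation. Choose $k\ge0$ so that

$$a_k>a_{k+1}\ \text{ if }k>0,\qquad \sum_{i>k}a_i\le\varepsilon,\qquad k\,h(a_{k+1})\le\varepsilon. \tag{3.4}$$

If $a$ has finitely many nonzero terms, let $k$ be their number. Otherwise $\liminf_i i\,h(a_i)=0$, since the opposite would give $a_i\ge c/(i\log i)$ for some $c>0$ and all large $i$. Take a large $i$ with $i\,h(a_i)\le\varepsilon$, and let $k+1$ be the first index at which the value $a_i$ occurs.

Choose $l$ in the same way for the sequence $b$. Let $\nu^\pm$ be $\lambda^\pm$ with its first $k$ rows and first $l$ columns deleted. For large $N$ its rows and columns have length at most $2\varepsilon N$. Let $Z^\pm$ and $\Theta^\pm$ be given by Proposition 3.3, and put

$$S=\sum_\pm\Bigl(\sum_{i\le k}I(a_i)+\sum_{j\le l}J(b_j)\Bigr).$$

**Proposition 3.4.** *For large $N$ there is a distribution $\Psi$ on $\mathbb Z$, within total variation distance $C\delta$ of $\Phi_\omega$, such that*

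$$P_\lambda(x)\preceq e^{(S+C\delta)N}Z^+Z^-\Bigl(\prod_{i=1}^N\Psi(x_i)+R(x)\Bigr),\qquad R\succeq0,\quad R(1^N)\le3e^{-N}.$$

*Proof.* Apply Lemma 2.2 and its reflection repeatedly. This bounds $P_\lambda$ by an $N$-independent constant times $P_\nu$ times one factor $g_r$ or $e_r$ for each deleted row or column. Here $\nu\in\mathbb{GT}_N$ has parts $\nu^\pm$, and the factors for the negative part are taken in the variables $x^{-1}$.

For a deleted row, $r=a_iN+o(N)$, and

$$g_r(x)\preceq\alpha_i^{-r}\prod_{s=1}^NG(\alpha_ix_s)=e^{NI(a_i)+o(N)}\prod_{s=1}^N\frac{G(\alpha_ix_s)}{G(\alpha_i)} .$$

Similarly, $e_r(x)\preceq e^{NJ(b_j)+o(N)}\prod_s(1-b_j+b_jx_s)$ for a deleted column.

A pattern with top row $\nu$ is determined by its positive and negative parts, which are tableaux of shapes $\nu^\pm$. At level $n$ their lengths add up to at most $\min(n,4\varepsilon N)$. So Lemma 2.1(b) gives, for large $N$,

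$$P_\nu(x)\preceq e^{C\varepsilon N}P_{\nu^+}(x)P_{\nu^-}(x^{-1}).$$

Now apply (3.3). Let $\Psi$ be the product of $\Theta^+(z)\Theta^-(z^{-1})$ and the factors of (1.2) with $i\le k$ and $j\le l$. For each sign, the omitted factors of (1.2) have total mean at most $2\varepsilon$. The Poisson parameters differ by at most $2\varepsilon+o(1)$, and the geometric variable is nonzero with probability $y\le\delta$. This gives the bound on the distance. ∎

### 3.4 Lower bound

**Proposition 3.5.** *For large $N$ we have $P_\lambda(1^N)\ge e^{(S-C\delta)N}Z^+Z^-$.*

*Proof.* Put $n_0=\lfloor3\varepsilon N\rfloor$ and $n=N-2n_0$. We sum over patterns which have a special form on the levels $n_0+s$, $0\le s\le n$. Fix a small $\eta>0$. It is sent to zero after $N\to\infty$, and constants in $O(\eta)$ may depend on $k$ and $l$.

*The patterns.* For each sign choose:

- nondecreasing integer sequences $r_i(s)$, $i\le k$, going from $\lfloor(a_{k+1}+(k+1-i)\eta)N\rfloor$ to $\lfloor(a_i-i\eta)N\rfloor$;
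- sequences $c_j(s)$, $j\le l$, with increments $0$ or $1$, going from $\lfloor(b_{l+1}+(l+1-j)\eta)N\rfloor$ to $\lfloor(b_j-j\eta)N\rfloor$;
- a chain of partitions $\varnothing=\nu(0)\prec\dots\prec\nu(n)=\nu^\pm$.

We require each $r_i$ and $c_j$ to stay within $\eta N/4$ of the linear function with the same endpoints. Let $\xi^\pm(s)$ be the diagram whose first $k$ rows are $r_i(s)$, whose first $l$ columns are $c_j(s)$, and whose remaining part is $\nu(s)$.

For large $N$, consecutive $r_i$ differ by at least $\eta N/4$, also when taken at adjacent times. Moreover, $r_k$ exceeds $l+\nu^\pm_1$ by at least $\eta N/4$. The same holds for the columns. Thus $\xi^\pm(s-1)\prec\xi^\pm(s)$. Next,

$$\ell(\xi^\pm(s))\le\Bigl(\bigl(1-\tfrac sn\bigr)\varepsilon+\tfrac sn\,b_1^\pm+O(\eta)\Bigr)N .$$

By the choice of $\varepsilon$, the two lengths add up to at most $n_0+s-\varepsilon N/2$. So $\xi^\pm(s)$ are the parts of a signature $\xi(s)\in\mathbb{GT}_{n_0+s}$, and these signatures interlace.

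*Their coefficients.* By Lemma 2.1(b), $\psi_{\xi(s)/\xi(s-1)}$ factors over the two signs, up to a relative error exponentially small in $N$. For one sign we apply (2.4) to each row $i$ which receives boxes.

- If $i\le k$, the factors with $j>i$ are exponentially close to $1$. The factor $j=i$ is exponentially close to $\mathsf f(1)/\mathsf f(q^{\Delta})=v_\Delta$, where $\Delta=r_i(s)-r_i(s-1)$.
- If row $i$ receives boxes of $\nu^\pm$, the factors with $j\le k+\ell(\nu^\pm)$ are those of $\psi_{\nu(s)/\nu(s-1)}$. Any other nontrivial factor has $j-i$ of order $N$.
- If row $i$ receives a box of a long column, every nontrivial factor has $j-i$ of order $N$.

Hence the product of the branching coefficients over $1\le s\le n$ equals

$$(1+o(1))\prod_\pm\prod_{s=1}^n\Bigl(\psi_{\nu(s)/\nu(s-1)}\prod_{i\le k}v_{r_i(s)-r_i(s-1)}\Bigr). \tag{3.5}$$

*The remaining levels.* The levels below $n_0$ contribute $P_{\xi(0)}(1^{n_0})\ge1$. The diagrams $\xi^\pm(n)$ are contained in $\lambda^\pm$, and only $O(\eta)N\le n_0$ boxes are missing. Add them, at most one per level, on the last $n_0$ levels. This is allowed because $\ell(\lambda^+)+\ell(\lambda^-)\le N-n_0$. By Lemma 2.1(a) and (b), these levels contribute at least $e^{-C\varepsilon N}$.

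*Summation.* The sum of (3.5) over the chains $\nu(\cdot)$ produces $P_{\nu^\pm}(1^n)\ge e^{-\delta N}Z^\pm$, by (3.2).

The total increment of $r_i$ is $n\bar a_i+O(1)$, where

$$\bar a_i=\frac{a_i-a_{k+1}-(k+1)\eta}{1-6\varepsilon}>0 .$$

Consider the random walk with step law $G(\alpha(\bar a_i)z)/G(\alpha(\bar a_i))$. By the local limit theorem, it has the required endpoint with probability of order $N^{-1/2}$. It leaves the prescribed tube with exponentially small probability. So the sum over $r_i$ is $e^{nI(\bar a_i)+o(N)}$. In the same way, there are $e^{nJ(\bar b_j)+o(N)}$ choices of $c_j$, with $\bar b_j\in(0,1)$ defined analogously.

It remains to compare the exponents as $\eta\to0$. Let $u=1-6\varepsilon$. Since $\log G(\alpha(a))\le a$, the definition of $I$ gives

$$uI(a/u)\ge I(a)-(1-u)a/u .$$

Concavity gives $I(a_i-a_{k+1})\ge I(a_i)-I(a_{k+1})$. By (3.4), the total loss over the rows is therefore at most

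$$kI(a_{k+1})+12\varepsilon\sum_ia_i\le C\varepsilon .$$

For the columns, the same argument applies with $\log(1+\beta)=-\log(1-b)\le Cb$. This bound is valid because $b_1/u\le 2b_1/(1+b_1)<1$. ∎

### 3.5 Final result

*Proof of Proposition 3.1.* By (2.7) and Propositions 3.4 and 3.5, for large $N$ and every $E\subset\mathbb Z^N$,

$$\mathbb P_\lambda(w\in E)\le e^{C\delta N}\bigl(\Psi^{\otimes N}(E)+3e^{-N}\bigr),$$

where $C$ does not depend on $\delta$. Fix $s\in\mathbb Z$ and $\zeta\in(0,1)$. Let $E$ be the event that the frequency of $s$ among the $w_i$ differs from its $\Phi_\omega$-probability by more than $2\zeta$. Choose $\delta$ with $C\delta<\zeta^2$. Hoeffding's inequality gives $\Psi^{\otimes N}(E)\le2e^{-2\zeta^2N}$, so $\mathbb P_\lambda(w\in E)\to0$. ∎

## 4 Gibbs measures

Let $\mathcal P$ be the set of distributions $\Phi$ on $\mathbb Z$ such that for every $N$

$$\Phi(z_1)\cdots\Phi(z_N)=\sum_{\lambda\in\mathbb{GT}_N}c_\lambda P_\lambda(z_1,\dots,z_N),\qquad c_\lambda\ge0. \tag{4.1}$$

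Setting $z_N=1$ shows that the measures $c_\lambda P_\lambda(1^N)$ are consistent with the kernels (1.1). So, by Section 2.4, $\Phi\in\mathcal P$ exactly when there is a Gibbs measure with i.i.d. weights of law $\Phi$. This measure is unique, and we denote it by $M^\Phi$. By Lemma 2.3, $\mathcal P$ is closed under weak limits.

### 4.1 Measures with independent weights

**Lemma 4.1.** *Every $\Phi_\omega$ belongs to $\mathcal P$. Under $M^\omega:=M^{\Phi_\omega}$ we have $\mathbb E\|\lambda^{(N)}\|\le(d^++d^-)N$.*

*Proof.* First let $\Phi$ be a finite product of factors $G(\alpha z^{\pm1})/G(\alpha)$ and $1-b+bz^{\pm1}$. By the Pieri rules, multiplication by each factor acts on $\mathbb{GT}_N$ as a Markov kernel which moves all entries in one direction. The expected total displacement is $N$ times the absolute mean of the factor. Starting from the zero signature, we obtain both claims for $\Phi$. The general case follows by a weak limit and Fatou's lemma, with the Poisson factors approximated by binomial ones. ∎

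**Lemma 4.2.** *Every Gibbs measure is a unique mixture of the $M^\Phi$, $\Phi\in\mathcal P$. Under $M^\Phi$, the law of $w_1$ under $\mathbb P_{\lambda^{(N)}}$ converges to $\Phi$ almost surely.*

*Proof.* The weights are exchangeable. By de Finetti's theorem they are conditionally i.i.d. given their limiting empirical distribution $\Phi$, and the mixing measure is unique. For every $N$, this $\Phi$ is a function of the rows above level $N$. Conditioning on it therefore preserves the Gibbs property, and so $\Phi\in\mathcal P$ almost surely.

For the second claim, $\mathbb P_{\lambda^{(N)}}(w_1=s)$ is a backward martingale. By exchangeability, it is a conditional expectation of the frequency of $s$ among $w_1,\dots,w_N$. The law of large numbers identifies its limit. ∎

**Lemma 4.3.** *If $\Phi\in\mathcal P$ is supported on $\mathbb Z_{\ge0}$ and has finite mean, then $\Phi=\Phi_\omega$ with $d^-=0$.*

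*Proof.* Since $P_\lambda\succeq z^\lambda$, only partitions occur in (4.1). Hence $\|\lambda^{(N)}\|=w_1+\dots+w_N=O(N)$ almost surely under $M^\Phi$. By a diagonal argument, $\lambda^{(N)}$ has a regular subsequence. Compare (1.3) along it with Lemma 4.2. ∎

### 4.2 Factorization

Besides the shift, we use the *tilt* $\Phi(z)\mapsto\Phi(rz)/\Phi(r)$, defined when $r>0$ and $\Phi(r)<\infty$. Both operations preserve $\mathcal P$. Both also preserve the family $\{\Phi_\omega\}$. Indeed, the tilt multiplies $\alpha_i^\pm$, $\gamma^\pm$ and $b_i^\pm/(1-b_i^\pm)$ by $r^{\pm1}$, and finiteness of $\Phi(r)$ keeps the $\alpha_i^\pm$ below $1$.

**Proposition 4.4.** *Every $\Phi\in\mathcal P$ equals $\Phi_\omega$ for a unique $\omega\in\Omega$.*

*Proof.* Write $\Phi=\sum\varphi_nz^n$, and shift so that $\varphi_0>0$.

*Exponential tails.* For $y\le i\le x$, the coefficient of $z_1^iz_2^{x+y-i}$ in $P_{(x,y)}$ is $v_{x-i}v_{i-y}/v_{x-y}$. It is bounded away from $0$ and $\infty$. So for $i\ge j$, by (4.1), the product $\varphi_i\varphi_j$ is comparable to $\sum_{x\ge i}c_{(x,i+j-x)}$. Hence

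$$\varphi_{i+r}\varphi_{j-r}\le C\varphi_i\varphi_j,\qquad i\ge j,\quad r\ge0. \tag{4.2}$$

Take $j=r$ with $C\varphi_r\le\varphi_0/2$. Then $\varphi_{i+r}\le\varphi_i/2$ for all $i\ge r$. The left tail is treated by reflection. Thus $\Phi$ is analytic near the unit circle.

After a tilt and a shift, $\Phi$ has no zeros on the circle and has winding number zero. Therefore

$$\Phi(z)=e^{s_0}F^+(z)F^-(z^{-1}),\qquad F^\pm(z)=\exp\sum_{k\ge1}s_{\pm k}z^k,$$

where the $s_k$ are real and decay exponentially.

*Positivity of the factors.* Define specializations $\rho^\pm$ by $p_k(\rho^\pm)=ks_{\pm k}/\kappa_k$, so that $\prod_iF^\pm(z_i)=\Pi(\rho^\pm;z)$. Fix a partition $\mu$. For $N\ge\ell(\mu)$, formulas (4.1), (2.5) and orthogonality give

$$\begin{aligned}0\le e^{-Ns_0}\Bigl\langle\prod_i\Phi(z_i),P_\mu\Bigr\rangle_N&=\bigl\langle\Pi(\rho^+;\cdot),\,P_\mu\Pi(\rho^-;\cdot)\bigr\rangle_N\\&=\sum_{\ell(\lambda)\le N}P_\lambda(\rho^+)\,Q_{\lambda/\mu}(\rho^-)\,B_\lambda\langle P_\lambda,P_\lambda\rangle_N .\end{aligned}$$

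The series $\sum_\lambda P_\lambda(\rho^+)Q_{\lambda/\mu}(\rho^-)$ converges absolutely by the Cauchy–Schwarz inequality. Indeed, $\sum_\lambda B_\lambda P_\lambda(\rho^+)^2$ and $\sum_\lambda B_\lambda^{-1}Q_{\lambda/\mu}(\rho^-)^2$ are finite by the Cauchy identities.

By (2.6) and dominated convergence, the displayed sum tends to $\Pi(\rho^-;\rho^+)P_\mu(\rho^+)$ as $N\to\infty$. Hence $P_\mu(\rho^+)\ge0$ for all $\mu$. By reflection the same holds for $\rho^-$.

Now (2.5) shows that $F^\pm/F^\pm(1)\in\mathcal P$, and Lemma 4.3 applies to both. Since $F^\pm$ have no zeros in the closed unit disc, all their parameters $b_i$ are less than $\frac12$. So $\Phi=\Phi_\omega$ for some $\omega\in\Omega$.

*Uniqueness.* Suppose $\Phi_\omega=\Phi_{\tilde\omega}$. After a common tilt, no $b$-parameter equals $\frac12$. Shift each of $\omega$ and $\tilde\omega$ so that all its $b$-parameters are below $\frac12$. Both resulting functions have winding number zero, so the two shifts coincide.

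With $\beta_j=b_j^+/(1-b_j^+)$, the Laurent coefficients of $\log\Phi_\omega$ satisfy

$$ks_k=\kappa_k\sum_i(\alpha_i^+)^k-\sum_j(-\beta_j)^k+\gamma^+\mathbf 1_{k=1},\qquad k\ge1 .$$

Let $u>0$ be the largest of the $\alpha_i^+$ and $\beta_j$, occurring $p$ times among the former and $p'$ times among the latter. Since $\kappa_k\to1$, we have

$$ks_ku^{-k}=p-(-1)^kp'+o(1).$$

This determines $u$, $p$ and $p'$. Subtracting these terms and iterating recovers $a^+$ and $b^+$, and then $\gamma^+$. The negative parameters are recovered in the same way. ∎

Lemma 4.1 and Proposition 4.4 prove Theorem 1.3. Together with Lemma 4.2, they also prove the first two claims of Theorem 1.2.

### 4.3 Necessity of linear growth

**Lemma 4.5.** *For every $L$, we have $\Phi_\omega([-L,L])\le\frac14$ once $d^++d^-$ is large enough.*

*Proof.* Let $X\sim\Phi_\omega$ be written as the sum of independent variables $X_i$ corresponding to the factors of (1.2). Let $\mathsf Q$ denote the largest atom of a distribution. Suppose that $\mathbb P(|X|\le L)>\frac14$, so that $\mathsf Q(X)\ge1/(8L+4)$.

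The inequality $\mathsf Q(X)\le\mathsf Q(X_i)$ bounds $a_1^\pm$ and $\gamma^\pm$. The Kolmogorov–Rogozin inequality [16],

$$\mathsf Q(X)\le C\Bigl(\sum_i(1-\mathsf Q(X_i))\Bigr)^{-1/2},$$

then bounds $\sum a_i^\pm$ and $\sum\min(b_i^\pm,1-b_i^\pm)$. So the variance of $X$ is bounded in terms of $L$, and hence so is $|\mathbb EX|=|d^+-d^-|$.

One of $b_1^+,b_1^-$ is at most $\frac12$, and the corresponding $d^\pm$ is bounded. Thus both are bounded. ∎

**Lemma 4.6.** *For each $A'\ge1$ there is $A>A'$ such that*

$$\mathbb P_\lambda\bigl(\|\lambda^{(n-1)}\|\le A'n\bigr)\le2^{-n}$$

*whenever $n\ge2$, $\lambda\in\mathbb{GT}_n$ and $\|\lambda\|>An$.*

*Proof.* Assume the event has positive probability. By interlacing, $\lambda_2\le A'n$, $\lambda_{n-1}\ge -A'n$ and $\|\lambda\|\le A'n+\lambda_1^++\lambda_1^-$. By reflection we may assume $\lambda_1\ge(A-A')n/2$.

Condition on all entries except $x_s=\lambda_1^{(s)}$, $s<n$. By Lemma 2.1(c), the conditional law of $(x_s)$ is uniform on the allowed sequences up to a factor $C^n$. Every nondecreasing sequence in $[A'n,\lambda_1]$ is allowed, whereas the event forces all $x_s\in[-A'n,A'n]$. Counting both kinds of sequences bounds the probability by

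$$C^n\left(\frac{(2A'+2)n}{(A-3A')n/2-1}\right)^{n-1}.$$

This is at most $2^{-n}$ for large $A$. ∎

**Proposition 4.7.** *If $w_1$ is tight under $\mathbb P_{\lambda(N)}$, then $\|\lambda(N)\|=O(N)$.*

*Proof.* Suppose that $\|\lambda(N)\|/N\to\infty$ along a subsequence. By Lemma 2.3, along a further subsequence the patterns converge in law to a Gibbs measure. We have shown that it is of the form $M=\int M^\omega\pi(d\omega)$.

Choose $L$ such that $\mathbb P_{\lambda(N)}(|w_1|>L)\le0.01$ for all $N$. Choose $A'$ so large that Lemma 4.5 applies whenever $d^++d^-\ge A'$, and

$$M\bigl(\|\lambda^{(n)}\|\le A'n\bigr)\ge0.9\quad\text{for all }n.$$

The latter is possible by Lemma 4.1 and Markov's inequality. Take $A$ from Lemma 4.6.

Any sequence of signatures $\mu\in\mathbb{GT}_n$ with $n\to\infty$ and $A'n\le\|\mu\|\le An$ has a regular subsequence. So (1.3) yields $n_0\ge4$ such that

$$\mathbb P_\mu(|w_1|\le L)\le\tfrac13\qquad\text{whenever }\mu\in\mathbb{GT}_n,\ \ n\ge n_0,\ \ A'n\le\|\mu\|\le An .$$

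Let $\tau$ be the largest $n$ with $\|\lambda^{(n)}\|\le An$, or $0$ if there is none. It is a stopping time for the downward chain. For large $N$ in our subsequence, $\tau<N$, and $\tau\ge n_0$ with probability at least $0.8$. By Lemma 4.6,

$$\mathbb P_{\lambda(N)}\bigl(\tau\ge n_0,\ \|\lambda^{(\tau)}\|<A'\tau\bigr)\le\sum_{n>n_0}2^{-n}<0.1 .$$

The Markov property at $\tau$ now gives $\mathbb P_{\lambda(N)}(|w_1|>L)\ge0.7\cdot\frac23$, a contradiction. ∎

### 4.4 Completing the proofs

*Proof of Theorem 1.1.* Condition 3 implies (1.3) by Section 3. It then implies condition 2, by Lemma 2.3 and because the law of the weights determines the law of $\lambda^{(K)}$. Condition 2 with $K=1$ implies condition 1.

Under condition 1, $w_1$ converges in law by Lévy's theorem, so $\|\lambda\|=O(N)$ by Proposition 4.7. Every subsequence therefore has a regular subsequence. By (1.3), all the limits have the same $\Phi_\omega$, and by Proposition 4.4 they coincide. Thus condition 3 holds. ∎

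*Proof of Theorem 1.2.* Only the law of large numbers remains. By Lemma 4.2, $M^\omega$-almost every sequence $\lambda^{(N)}$ satisfies condition 1 of Theorem 1.1 with limit $\Phi_\omega$. Hence it is regular, and its limit is $\omega$. ∎

## 5 Two special cases

### 5.1 Kerov's conjecture

Let $\rho$ be a specialization with $P_\lambda(\rho)\ge0$ for all partitions $\lambda$, and let $F(z)=\sum_rg_r(\rho)z^r$. By (2.5), the formal products $\prod_iF(z_i)$ have nonnegative Macdonald expansions.

The proof of (4.2) does not use convergence, and it gives $g_{i+1}(\rho)\le Cg_1(\rho)g_i(\rho)$ for $i\ge1$. So $F$ has a positive radius of convergence. After rescaling $z$ and normalizing, Lemma 4.3 applies and yields

$$F(z)=e^{\gamma z}\prod_{i\ge1}\frac{(t\alpha_iz;q)_\infty}{(\alpha_iz;q)_\infty}\,(1+\beta_iz),$$

with nonnegative summable parameters. This is the theorem of Matveev [11].

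### 5.2 Noncolliding walks

Suppose that the only nonzero frequencies are $b_1^+,\dots,b_m^+\in(0,1)$ and that $\gamma^\pm=0$. Put $\beta_j=b_j^+/(1-b_j^+)$. By the dual Cauchy identity, $\lambda^{(N)}$ under $M^\omega$ is a Markov chain in $N$ with transition probabilities

$$\mu\to\lambda:\qquad \frac{\psi_{\lambda/\mu}(q,t)}{\prod_j(1+\beta_j)}\cdot\frac{P_{\lambda'}(\beta_1,\dots,\beta_m\mid t,q)}{P_{\mu'}(\beta_1,\dots,\beta_m\mid t,q)} .$$

The particles $\lambda_j'+m-j$ then perform the Macdonald noncolliding Bernoulli walks that come from the Cauchy identity, see [15, Section 2.5].

In [15], the branching rule under the principal specialization produced walks of a new kind. Theorem 1.2 shows that this does not happen for Gibbs measures with equal variables. Every extreme one is built from the row, column and Poisson steps of the Cauchy identities, taken in the two directions.
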